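\documentclass[11pt]{llncs}
\usepackage{amssymb,amsmath,fullpage}
\newcommand{\act}[1]{\stackrel{#1}{\longrightarrow}}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\pre}[1]{k{:}#1}
\newcommand{\at}[2]{\langle #1,#2\rangle}
\spnewtheorem{fact}{Fact}{\bfseries}{\itshape}

\title{Dividing Line for Top-Down Languages:\\ LL($k$) Is Decidable, LL Is Not}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
Rosenkrantz and Stearns showed that one can decide whether an LR grammar is LL($k$) for some $k$.
S\'enizergues proved that equivalence of deterministic PDA is decidable.
Neither result tells whether a deterministic \emph{language} has a top-down grammar.
We settle this question.
Given a deterministic PDA and a number $k$, it is decidable whether its language is LL($k$).
It is undecidable whether the language is LL($k$) for some $k$, even for real-time deterministic one-counter automata.
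The method also decides whether a normed PDA process is bisimilar to some normed BPA process.
\end{abstract}

\section{Introduction}

\begin{quote}
\emph{Given a deterministic pushdown automaton, can one tell whether its language has a top-down parser?}
\end{quote}
The languages of deterministic pushdown automata (DPDA)~\cite{GG} are those that can be parsed bottom-up.
Top-down parsing with $k$ letters of lookahead is captured by the LL($k$) grammars~\cite{LS,RS}.
The LL($k$) languages form a strict hierarchy~\cite{KS}.
Its union, the class of LL languages, misses deterministic languages as plain as $\{a^nb^n\}\cup\{a^nc^n\}$.
The reason is that a top-down parser has no control state in which to carry information past a pop.
There are familiar heuristics for rewriting a grammar into LL form.
The question above asks whether one can tell when such a rewriting exists.

Questions of this kind are known as subclass containment problems~\cite{Val,FG}.
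One can decide whether a deterministic language is regular~\cite{Ste}, and whether it is accepted in real time by empty stack~\cite{OIH}.
Containment in the simple and the nonsingular machines has also been studied, see~\cite{Oya}.
Rosenkrantz and Stearns~\cite{RS} answered the top-down question for a given LR grammar and for the language of an arbitrary PDA.
S\'enizergues' theorem~\cite{Sen01} lets one verify a proposed LL grammar against a DPDA, but gives no way to conclude that none exists.
To our knowledge the two middle entries of Fig.~\ref{fig-before} have remained open.

\begin{figure}[t]
\begin{center}
\begin{tabular}{|l||c|c|}\hline
 & LL($k$) for a given $k$ & LL($k$) for some $k$\\ \hline\hline
An LR grammar & Decidable~\cite{RS} & Decidable~\cite{RS}\\ \hline
The language of a DPDA & ? & ?\\ \hline
The language of a PDA & \ Undecidable~\cite{RS}\ & \ Undecidable~\cite{RS}\ \\ \hline
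\end{tabular}
\end{center}
\caption{Decidability of Top-Down Properties\label{fig-before}}
\end{figure}

The question has a counterpart in process theory, where a PDA with one state is called a BPA.
Bisimilarity of PDA processes is decidable~\cite{Sti,Sen05}, and Fu and Yin~\cite{FY} examined how far this extends in the presence of silent transitions.
Jan\v{c}ar~\cite{Jan} showed that one can decide whether a PDA process is bisimilar to some finite-state process.
BPA is the next level of the hierarchy, and it is strictly weaker than PDA~\cite{CM}.
Here too one wants to know whether the control states can be removed.

We prove the following.
\begin{enumerate}
\item Given a DPDA and $k$, it is decidable whether its language is LL($k$).
\item It is $\Sigma^0_1$-complete whether the language of a DPDA is LL. This holds already for real-time DPDA with a single stack symbol.
\item It is decidable whether a normed real-time PDA process is bisimilar to a normed BPA process.
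\end{enumerate}

The positive results rest on a normal form in which the height of the stack equals the distance to termination.
The recent determinization theorem for min-plus automata~\cite{AAS} is used to decide whether this form exists.
The normal form is related to height-deterministic PDA~\cite{NS}, and the condition for its existence is close in spirit to Valiant's nonsingularity~\cite{Val}.
The negative result exploits the fact that unambiguous factorizations of languages are far from unique, a phenomenon studied in~\cite{AR}.
We make the choice of a factorization encode a computation of a two-counter machine.

Section~\ref{sec-prelim} fixes the notation and states the results we quote.
Section~\ref{sec-jump} establishes the normal form.
Sections~\ref{sec-bpa} and~\ref{sec-llk} prove the two decidability theorems.
Section~\ref{sec-undec} proves the undecidability theorem, and Section~\ref{sec-concl} lists what remains open.

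\section{PDA and Top-Down Grammars}\label{sec-prelim}

A PDA has finite sets $Q$ of states, $V$ of stack symbols and $\Sigma$ of letters, and finitely many rules $pX\act{\ell}q\alpha$ with $\ell\in\Sigma\cup\{\epsilon\}$.
A \emph{process} is a word $p\alpha\in QV^*$, and the rule above induces the transitions $pX\beta\act{\ell}q\alpha\beta$.
A PDA is \emph{real-time} if it has no $\epsilon$-rules.
The DPDA given as input in our first two results is arbitrary.
All other PDA's in this paper are real-time.

A process with empty stack is \emph{terminated}.
We write $p\alpha\to^*q$ if $p\alpha$ can terminate in state $q$, and $d(p\alpha,q)$ for the least number of steps needed ($\infty$ if it cannot).
The \emph{language} of a process is the set of words that lead it to termination, and its \emph{norm} is $\nm{p\alpha}=\min_q d(p\alpha,q)$.
A transition lowers the norm by at most one.
A process is \emph{normed} if every process reachable from it has finite norm.

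Bisimilarity $\sim$ is the largest symmetric relation such that $P\sim P'$ and $P\act{a}Y$ imply $P'\act{a}Y'$ for some $Y'\sim Y$.
On normed processes it preserves the norm.
On deterministic normed processes it coincides with equality of languages.
We identify such a process with its language, which is prefix-free.

For a language $M$ let $\nm M$ be the length of a shortest word, and let $u^{-1}M=\{w\mid uw\in M\}$.
The nonempty languages $u^{-1}M$ are the \emph{residuals} of $M$.
We write $\pre w$ for the prefix of $w$ of length $\min(k,|w|)$, and $\pre M$ for $\{\pre w\mid w\in M\}$.
Throughout, $k\ge1$.
We also view a language as a series with coefficients $0$ and $1$ in $\mathbb Z\langle\!\langle\Sigma\rangle\!\rangle$.
An unambiguous product of languages is then a product of series.
Since this ring has no zero divisors, nonempty factors can be cancelled from unambiguous products.

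A context-free grammar is LL($k$) if the following holds for every left sentential form $uN\gamma$ and all rules $N\to\alpha$, $N\to\alpha'$:
if $\alpha\gamma\Rightarrow^*w$, $\alpha'\gamma\Rightarrow^*w'$ and $\pre w=\pre w'$, then $\alpha=\alpha'$.
Rules $N\to\epsilon$ are allowed.
Thus each move of the top-down parser is determined by its stack and the next $k$ letters.

A language $L$ is LL($k$) if and only if $L\$$ is, where $\$$ is a fresh letter.
In one direction add a rule $S'\to S\$$.
In the other, turn $\$$ into a nonterminal with the single rule $\$\to\epsilon$.

We use the following published results.

\begin{fact}[\cite{Sen01,Sen05}]\label{f-sen}
Language equivalence of DPDA and bisimilarity of real-time PDA processes are decidable.
\end{fact}

\begin{fact}[\cite{OIH}]\label{f-rt}
It is decidable whether the language of a DPDA is accepted by a real-time DPDA by empty stack.
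\end{fact}

\begin{fact}[\cite{AAS}]\label{f-det}
It is decidable whether a min-plus weighted automaton with integer weights is equivalent to a deterministic one. If it is, such an automaton can be computed.
\end{fact}

\begin{fact}[\cite{RS}]\label{f-rs}
For given $k$ it is decidable whether a grammar is LL($k$). An LL($k$) grammar is unambiguous and can be converted into a DPDA. An LL($k$) language without the empty word has an LL($k+1$) grammar in Greibach normal form.
\end{fact}

\begin{fact}[\cite{Mor}]\label{f-mor}
Halting is $\Sigma^0_1$-hard for deterministic reversible two-counter machines started in a configuration without predecessors.
\end{fact}

Here reversible means that every configuration has at most one predecessor.

A real-time DPDA process with nonempty language can be made normed.
One records in each stack symbol the states from which the stack below it can be emptied, and deletes the moves that lead to an empty language.

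\section{Bounded Jump Property}\label{sec-jump}

Let $P$ be a normed process, and let ``reachable'' mean reachable from $P$.
We say that $P$ has \emph{bounded jumps} if there is a $K$ such that no transition of a reachable process raises the norm by more than $K$.
This property is invariant under bisimilarity.
Normed BPA processes have it, because their norm is additive.

A PDA is \emph{graded} if every pair $pX$ has a rule of the form $pX\act{a}q$.
In a graded PDA $\nm{p\alpha}=|\alpha|$, so all processes are normed and have bounded jumps.
We show that, up to bisimilarity, these are the only processes with bounded jumps.

\subsection{Graded Form}

\begin{lemma}\label{l-gap}
If $P$ has bounded jumps, there is a $g$ such that $\nm{q\beta}\le\nm{q'\beta}+g$ whenever $p\alpha\beta$ is reachable, $p\alpha\to^*q$ and $p\alpha\to^*q'$.
\end{lemma}
\begin{proof}
Assume $\alpha\neq\epsilon$, since otherwise $q=q'$.
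Take a path from $P$ to $p\alpha\beta$, and its longest final part on which the stack is higher than $\beta$.
This part starts in a process $r\gamma\beta$, where $|\gamma|$ is bounded by the length of $P$ or of a rule.
We have $r\gamma\to^*q$ and $r\gamma\to^*q'$.
As there are finitely many $r\gamma$, both $q\beta$ and $q'\beta$ are reachable from $r\gamma\beta$ within a bounded number $m$ of steps.
Take $g=m(K+1)$.
\qed\end{proof}

\begin{lemma}\label{l-jump}
It is decidable whether $P$ has bounded jumps.
\end{lemma}
\begin{proof}
The reachable processes form an effectively regular subset of $QV^*$~\cite{Buc}.
Let $f(Y)=\nm Y$ if $Y$ is reachable, and $f(Y)=\infty$ otherwise.
The function $f$ is computed by a min-plus automaton that reads $Y$ from left to right.
It moves from $q$ to $q'$ on $X$ with weight $d(qX,q')$, and runs a DFA for the reachable processes in parallel.

Suppose $P$ has bounded jumps.
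We claim that $f$ is then computed by a deterministic automaton.
Apply the usual subset construction, which stores the vector of least weights normalized to minimum $0$, but discard all entries larger than $g$.
The resulting automaton is finite, and it never underestimates a weight.
Let $p\alpha\beta$ be reachable, and let a shortest terminating path expose $\beta$ in state $q$.
By Lemma~\ref{l-gap}, $d(p\alpha,q)\le d(p\alpha,q')+g$ for all $q'$.
So no entry along this path is discarded, and the automaton computes $f$.

Now apply Fact~\ref{f-det}.
If $f$ is not determinizable, the jumps are unbounded.
Otherwise take a deterministic automaton for $f$.
For each rule $pX\act{a}q\alpha$ we must check that $f(q\alpha\beta)-f(pX\beta)$ is bounded above over the reachable $pX\beta$.
Run two copies of the automaton on $\beta$, weighted by the difference of their weights.
The difference is bounded above if and only if the trimmed product has no cycle of positive weight.
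\qed\end{proof}

For a normed process $Y$ and $j\le\nm Y$, consider the paths from $Y$ that stop at their first process of norm $j$.
They form a rooted labelled graph, the \emph{cap} of $Y$ of \emph{depth} $\nm Y-j$.
Its vertices of norm $j$ are its \emph{exits}, and their set is denoted by $F_j(Y)$.
This set is finite, since the height of a stack is at most the norm.
The norm of a vertex is $j$ plus its distance to the exits.

\begin{lemma}\label{l-cap}
If $P$ has bounded jumps, then for each $m$ the reachable processes have finitely many caps of depth $m$ up to isomorphism.
\end{lemma}
\begin{proof}
All but finitely many processes have the form $Y=p\alpha\beta$ with $|\alpha|=m+g+1$.
Let $S=\{q\mid p\alpha\to^*q\}$ and $\mu=\min_{q\in S}\nm{q\beta}$.
For $q\in S$ we have $\nm{q\beta}\le\mu+g<\nm Y-m$.
So the cap consists of processes $r\gamma\beta$ with $\gamma\ne\epsilon$.
Their norms are $\min_{q\in S}(d(r\gamma,q)+\nm{q\beta})$.
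Hence the cap is determined by $p\alpha$ and the numbers $\nm{q\beta}-\mu\in[0,g]$ for $q\in S$.
\qed\end{proof}

\begin{theorem}\label{t-graded}
It is decidable whether a normed process $P$ is bisimilar to a process of a graded PDA. This is the case if and only if $P$ has bounded jumps. The graded PDA can then be computed, and is deterministic if $P$ is.
\end{theorem}
\begin{proof}
By Lemma~\ref{l-jump} and Fact~\ref{f-sen} it suffices to show that bounded jumps imply the existence of the graded PDA, which can then be found by enumeration.
Let $n$ bound the number of exits of all caps of $P$ and of all caps of depth at most $K+1$ of reachable processes.
The states are $1,\dots,n$.
A \emph{labelled cap} is a depth one cap of a reachable process whose exits are labelled by states.
A symbol is a list of at most $n$ labelled caps, taken up to isomorphism.
There are finitely many symbols by Lemma~\ref{l-cap}.

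Let the $i$-th entry of a symbol $X$ be the cap of $Y$, with $\nm Y=j$.
Each transition $Y\act{a}Y'$ gives one rule.
\begin{itemize}
\item If $Y'$ is an exit with label $l$, the rule is $iX\act{a}l$.
\item Otherwise $\nm{Y'}=j+h$ with $0\le h\le K$. Enumerate the sets $F_{j+h}(Y'),\dots,F_j(Y')$, which lie inside the cap. Let $X_e$ list the depth one caps of the members of $F_{j+e}(Y')$. For $e>0$ label their exits by their positions in $F_{j+e-1}(Y')$, and for $e=0$ keep the labels they have in $X$. The rule is $iX\act{a}1X_h\cdots X_0$.
\end{itemize}
Since $Y$ has a norm-reducing transition, $iX$ has a popping rule.
If $X$ has fewer than $i$ entries, give $iX$ one arbitrary popping rule.

Let $\mathbf y_m,\dots,\mathbf y_0$ be lists of reachable processes, the members of $\mathbf y_e$ having norm $e$.
Say that $X_m\cdots X_1$ \emph{describes} them if each $X_e$ lists the depth one caps of the members of $\mathbf y_e$, every exit being labelled by a position at which it occurs in $\mathbf y_{e-1}$.
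In this case relate $iX_m\cdots X_1$ to the $i$-th member of $\mathbf y_m$.
By the construction of the rules this relation is a bisimulation.
The lists $F_e(P)$ for $e\le\nm P$ provide a process related to $P$.
\qed\end{proof}

\subsection{Local Properties}

Fix a process $P$ of a graded PDA, and let $E(\beta)=\{(p,q)\mid p\beta\sim q\beta\}$.
The next lemma says that $E(\beta)$ is all that matters about the lower part of a stack.
It plays the role of the recursive constants of~\cite{Sti,FY}.

\begin{lemma}\label{l-local}
If $E(\beta)=E(\beta')$ and $p\alpha\beta\sim q\alpha'\beta$, then $p\alpha\beta'\sim q\alpha'\beta'$.
\end{lemma}
\begin{proof}
Bisimilar processes have stacks of equal height, so $|\alpha|=|\alpha'|$.
If both are empty, the claim is the hypothesis.
If neither is, then matching transitions over $\beta$ are also transitions over $\beta'$.
Hence the pairs in the conclusion, together with $\sim$, form a bisimulation.
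\qed\end{proof}

In particular $E(X\beta)$ depends only on $X$ and $E(\beta)$.
By Fact~\ref{f-sen} we can construct the finite automaton that computes $E$ from the bottom of the stack, together with a stack for each of its states.

The \emph{frontier} of $Y=p\alpha\beta$ at \emph{level} $|\beta|$ is the pair $(S,\beta)$ with $S=\{q\mid p\alpha\to^*q\}$.
Thus $F_{|\beta|}(Y)=\{q\beta\mid q\in S\}$.
The \emph{$c$-type} of a frontier $(S,\beta)$ consists of $S$, the top $\min(c,|\beta|)$ symbols of $\beta$, and the value of $E$ on the rest of $\beta$.
A property of frontiers is \emph{local} if, for some known $c$, it depends only on the $c$-type.
It \emph{recurs} if there is a $B$ such that, in every reachable process, any $B$ consecutive levels include one whose frontier has the property.

\begin{lemma}\label{l-recur}
If a local property is decidable, then it is decidable whether it recurs. If its complement is semidecidable, then it is semidecidable that it does not recur.
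\end{lemma}
\begin{proof}
List the $c$-types of the frontiers of each reachable process from top to bottom.
These lists form an effectively regular language.
Indeed the reachable processes form a regular set, $S$ is computed by a finite automaton from the top, and $E$ by one from the bottom.
The property fails to recur if and only if a trim automaton for this language has a cycle labelled only by types that lack the property.
\qed\end{proof}

\section{Decidability of the BPA Property}\label{sec-bpa}

Call a frontier $(S,\beta)$ \emph{thin} if $S\times S\subseteq E(\beta)$.
At a thin frontier the control state carries no information.
Thinness is local and decidable.

\begin{lemma}\label{l-thin}
A process $P$ of a graded PDA is bisimilar to a normed BPA process if and only if thinness recurs.
\end{lemma}
\begin{proof}
Let a reachable process $Y$ be bisimilar to a normed BPA process $\gamma$.
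For every suffix $\gamma'$ of $\gamma$ we have $F_{\nm{\gamma'}}(\gamma)=\{\gamma'\}$.
By matching paths, all members of $F_{\nm{\gamma'}}(Y)$ are bisimilar to $\gamma'$.
The norms of consecutive suffixes differ by the norm of a symbol, so thinness recurs.

Conversely suppose thinness recurs with bound $B$.
The symbols of the BPA are the triples $[p,\alpha,E(\beta)]$ such that $1\le|\alpha|\le B$, $p\alpha\beta$ is reachable, and its frontier at level $|\beta|$ is thin.

Let $p\alpha\beta$ be reachable with a thin frontier at level $|\beta|$, where $\alpha$ now has any length.
Split $\alpha=\alpha_1\cdots\alpha_m$ at thin frontiers, with $1\le|\alpha_i|\le B$.
Put $p_1=p$ and choose $p_{i+1}$ with $p_i\alpha_i\to^*p_{i+1}$.
Define
\[W(p\alpha,\beta)=[p_1,\alpha_1,E_1]\cdots[p_m,\alpha_m,E_m],\qquad E_i=E(\alpha_{i+1}\cdots\alpha_m\beta).\]
These triples are symbols, because a subset of a thin frontier is thin.
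For each symbol $[p,\alpha,E]$ fix a witness $\beta$.
For each transition $p\alpha\act{a}p'\alpha'$ add the rule $[p,\alpha,E]\act{a}W(p'\alpha',\beta)$.

Define a relation $\mathcal R$ by induction on the BPA process.
The empty word is related to the terminated processes.
We let $[p,\alpha,E]\gamma\mathrel{\mathcal R}Y$ if $Y\sim p\alpha\beta'$ for some $\beta'$ such that $E(\beta')=E$ and $\gamma\mathrel{\mathcal R}q\beta'$ whenever $p\alpha\to^*q$.

In this situation every transition $p\alpha\act{a}p'\alpha'$ satisfies $W(p'\alpha',\beta)\gamma\mathrel{\mathcal R}p'\alpha'\beta'$.
This follows by downward induction along the splitting of $\alpha'$.
By Lemma~\ref{l-local} the relations $E_i$ are the same over $\beta'$ as over $\beta$.
By thinness, every $q$ with $p_i\alpha_i\to^*q$ satisfies $(q,p_{i+1})\in E_i$.
So $\mathcal R$ is a bisimulation, and the same induction gives $W(P,\epsilon)\mathrel{\mathcal R}P$.
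Every symbol has a rule, so this BPA process is normed.
\qed\end{proof}

Theorem~\ref{t-graded} and Lemmas~\ref{l-recur} and~\ref{l-thin} give the first main result.

\begin{theorem}\label{t-bpa}
It is decidable whether a normed real-time PDA process is bisimilar to some normed BPA process.
\end{theorem}

The BPA constructed above is deterministic if the PDA is.
With Fact~\ref{f-rt} this yields a test for simple languages, for which we claim no novelty.

\section{Decidability of LL($k$)}\label{sec-llk}

Thin frontiers are not enough for LL($k$), because a nonterminal may end at a position that is recognized only by looking ahead.
We replace them by the following notion.
In this section $k$ is fixed.

\subsection{Cuts}

\begin{definition}
A \emph{cut} of a nonempty prefix-free language $N$ is a pair $(A,Z)$ with $A\subseteq\Sigma^*$ and $Z\subseteq\Sigma^k$ such that
\begin{enumerate}
\item every word of $N$ has exactly one factorization $uzw$ with $u\in A$ and $z\in Z$, and
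\item for each $z\in Z$ the language $(uz)^{-1}N$ is nonempty and is the same for all $u\in A$.
\end{enumerate}
Its \emph{right factor} is $R=\bigcup_{z\in Z}z\cdot(uz)^{-1}N$, and its \emph{level} is $\nm R$.
\end{definition}

Thus $N=AR$ unambiguously and $Z=\pre R$.
By cancellation a cut of $N$ is determined by its right factor.
For every $u\in A$ we have
\begin{equation}\label{e-R}
R=\{w\in u^{-1}N\mid \pre w\in Z\},\qquad\text{hence}\qquad\nm{u^{-1}N}\le\nm R .
\end{equation}

\begin{lemma}\label{l-cut}
Let $(A,Z)$ be a cut of $N$ with right factor $R$.
\begin{enumerate}
\item Every prefix $w$ of a word of $AZ$ satisfies $\nm{w^{-1}N}>\nm R-2k$.
\item If $(A_1,Z_1)$ is a cut of $N$ with right factor $R_1$ and $\nm{R_1}\ge\nm R+2k$, then $A=A_1A_2$, where $(A_2,Z)$ is a cut of $R_1$ with right factor $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $w$ be a prefix of $u\in A$, and suppose $\nm{w^{-1}N}\le\nm R-k$.
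A shortest word of $N$ with prefix $w$ has a factorization $u'z'w'$, and $|z'w'|\ge\nm R$.
Hence $u'z'$ is a prefix of $w$, and the words of $uR$ have two factorizations.
This is impossible, so $\nm{w^{-1}N}>\nm R-k$.
Another $k$ letters lower the norm by at most $k$.

2. By part 1 and (\ref{e-R}), no prefix of a word of $A_1Z_1$ lies in $A$.
Fix $u_1\in A_1$ and let $A_2=\{u\mid u_1u\in A,\ \pre u\in Z_1\}$.
The words of $N$ with a prefix in $u_1Z_1$ are those of $u_1R_1$, and their factorizations for $(A,Z)$ lie beyond that prefix.
So $(A_2,Z)$ is a cut of $R_1$ with right factor $R$.
Now cancel $R$ in $AR=A_1A_2R$.
\qed\end{proof}

A prefix-free language has \emph{dense cuts} if there is a $B$ such that, for every residual $Y$, any $B$ consecutive integers in $[0,\nm Y]$ include the level of a cut of $Y$.

\begin{lemma}\label{l-nec}
If $M=L\$$ is a nonempty LL($k$) language, then it is the language of a deterministic graded process, and it has dense cuts.
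\end{lemma}
\begin{proof}
Consider an LL($k$) grammar for $M$ and a prefix $u=u_0u_1$ of a word of $M$.
Here $|u_1|=k$, or $u_0=\epsilon$ if $|u|<k$.
The moves of the parser until it has consumed $u_0$ are determined by $u$.
If $\gamma$ is its stack at that point and $L(\gamma)$ is the language generated by $\gamma$, then
\begin{equation}\label{e-res}
u^{-1}M=u_1^{-1}L(\gamma).
\end{equation}

First apply this, with $k+1$ in place of $k$, to the grammar in Greibach normal form given by Fact~\ref{f-rs}.
Its parser reads one letter per move, and on a word of $M$ it has at most $k+1$ symbols left when it reads $\$$.
If the top $k+1$ symbols are kept in the control, that move can empty the stack.
So $M$ is accepted by a real-time DPDA.

Write $\gamma=\alpha\beta$ with $|\alpha|=\min(|\gamma|,k+2)$.
For a letter $a$ and $v\in\{u_1,u_1a\}$ we have $v^{-1}L(\gamma)=(v^{-1}L(\alpha))L(\beta)$, and there are finitely many pairs $(v,\alpha)$.
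So the norms of the residuals $u^{-1}M$ and $(ua)^{-1}M$ differ by at most a constant $K$.
Theorem~\ref{t-graded} provides the graded process.

Now apply (\ref{e-res}) to the LL($k$) grammar.
Let $\gamma=\alpha\beta$, where $\nm{L(\alpha)}\ge k$ and $\nm{L(\beta)}\ge k$, and let $Z=\pre L(\beta)$.
Suppose a word of $L(\gamma)$ has a prefix $vz$ with $v\in L(\alpha)$ and $z\in Z$.
The parser treats it like a word of $vL(\beta)$ with the same prefix, until it has consumed $v$ and its stack is $\beta$.
Hence $v$ is unique, and $(vz)^{-1}L(\gamma)=z^{-1}L(\beta)$.
It follows that $(u_1^{-1}L(\alpha),Z)$ is a cut of $u^{-1}M$ of level $\nm{L(\beta)}$.

As the splitting of $\gamma$ varies, these levels have bounded gaps and come within a bounded distance of both $0$ and $\nm{L(\gamma)}$.
Finally $\nm{u^{-1}M}\le\nm{u_0^{-1}M}+kK\le\nm{L(\gamma)}+kK$.
\qed\end{proof}

\subsection{From Cuts to Grammars}

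Now let $M$ be the language of a deterministic graded process $P$, whose jumps are bounded by $K$.
A \emph{slice} of a process $Y$ is a nonempty language $N=\{w\in Y\mid \pre w\in W\}$, where $W$ is a set of words of length at most $k$.
We have $\nm Y\le\nm N\le\nm Y+k(K+1)$.
There are therefore finitely many slices of each norm.

Residuals of slices of reachable processes are again slices of reachable processes.
By (\ref{e-R}), so are right factors of their cuts.
In particular each slice has finitely many cuts.

\begin{lemma}\label{l-transfer}
Let $(A,Z)$ be a cut of level at least $|\beta|+2k$ of the slice $N$ of $p\alpha\beta$ given by $W$, where $|\alpha|\ge k$. Let $E(\beta')=E(\beta)$.
Then the right factor has the form $\bigcup_{z\in Z}z\cdot(r_z\gamma_z\beta)$ with $\gamma_z\neq\epsilon$, and $(A,Z)$ is a cut of the slice $N'$ of $p\alpha\beta'$ given by $W$, with right factor $\bigcup_{z\in Z}z\cdot(r_z\gamma_z\beta')$.
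\end{lemma}
\begin{proof}
No prefix $w$ of a word of $AZ$ exposes $\beta$.
For $|w|<k$ this holds because $|\alpha|\ge k$.
For $|w|\ge k$ the language $w^{-1}N$ is that of the process reached by $w$, and Lemma~\ref{l-cut}(1) applies.

For fixed $z$, the processes reached by the words of $Az$ are bisimilar.
By Lemma~\ref{l-local} they remain so over $\beta'$.
This gives the second condition for a cut, and the form of the right factors.

A word of $N'$ has a prefix that pops $\alpha$, and this prefix extends to a word of $N$.
So it has a prefix in $AZ$.
Two factorizations of a word of $N'$ would give two factorizations of a word of $N$.
\qed\end{proof}

\begin{lemma}\label{l-suff}
If $M$ has dense cuts, then it is LL($k$).
\end{lemma}
\begin{proof}
In this proof a slice is a slice of a reachable process.
A cut $(A,Z)$ of $Y$ with $\nm A\ge k$ restricts to a cut of each slice of $Y$, with the same right factor.
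So for some $B$, every slice $N$ with $\nm N\ge B$ has a cut of level in $[\nm N-B,\nm N-1]$.
We also admit the \emph{trivial cut} $(N,\{\epsilon\})$, with right factor $\{\epsilon\}$.
Call a cut $(A,Z)$ \emph{small} if $\nm A\le B+2k$.

Let $(A,Z)$ be a cut of a slice $N$, with right factor $R$.
If it is not small, then $N$ has a small cut of level at least $\nm R+2k$ and less than $\nm N$.
Using Lemma~\ref{l-cut}(2) repeatedly (its conclusion is immediate for trivial cuts), we obtain a \emph{decomposition}
\[(A_1,Z_1)\cdots(A_m,Z_m),\qquad A=A_1\cdots A_m,\quad Z_m=Z.\]
Here each $(A_i,Z_i)$ is a small cut of a slice, and $Z_i=\pre(A_{i+1}\cdots A_mR)$.

There are finitely many small cuts of slices.
The trivial ones belong to slices of bounded norm.
For the others, write a process with a long stack as $p\alpha\beta$ with $|\alpha|=B+4k$.
By Lemma~\ref{l-transfer} we may replace $\beta$ by a fixed stack with the same value of $E$.
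This leaves finitely many slices, each with finitely many cuts.

The nonterminals of the grammar are the small cuts of slices and a start symbol.
The start symbol has one rule, leading to a decomposition of $(M,\{\epsilon\})$.
For each other nonterminal $(A,Z)$ fix a slice $N=AR$ of which it is a cut.
If $\epsilon\in A$, add the rule $(A,Z)\to\epsilon$.
If $a^{-1}A\ne\emptyset$, then $(a^{-1}A)R$ is a slice.
Indeed it is obtained from $a^{-1}N$ by removing, in case $\epsilon\in A$, the words $w$ with $\pre(aw)\in Z$.
The pair $(a^{-1}A,Z)$ is a cut of this slice.
Add the rule $(A,Z)\to a\,\delta$, where $\delta$ is a decomposition of that cut.
By induction on the length of words, $(A,Z)$ generates $A$.

By induction on derivations, every word $w$ generated to the right of a nonterminal $(A,Z)$ satisfies $\pre w\in Z$.
Two rules that begin with letters begin with different letters.
A conflict with the $\epsilon$-rule would give $\epsilon\in A$, a nonempty $u\in A$, and $z,z'\in Z$ with $z=\pre(uz')$.
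Then a word of $N$ with prefix $uz'$ would have two factorizations.
For a trivial cut, $\epsilon\in A$ implies $A=\{\epsilon\}$.
So the grammar is LL($k$).
\qed\end{proof}

\subsection{Decision Procedure}

Call a frontier $(S,\beta)$ \emph{cuttable} if the processes $q\beta$, $q\in S$, have cuts with a common right factor of norm $|\beta|-1$.

\begin{lemma}\label{l-cuttable}
Cuttability is local and its complement is semidecidable. It recurs if and only if $M$ has dense cuts.
\end{lemma}
\begin{proof}
Lemmas~\ref{l-local} and~\ref{l-transfer} show that cuttability depends only on the $(2k+1)$-type.

For a given frontier there are finitely many candidates for the right factor $R$, namely the slices of norm $|\beta|-1\ge k$.
Fix a candidate and a state $q\in S$, and put $Z=\pre R$.
A set $A$ gives a cut of $q\beta$ with right factor $R$ if and only if the following constraints hold.
\begin{itemize}
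\item Each word of $q\beta$ has exactly one prefix in $A$ that is followed by a word of $Z$.
\item A word $u$ is in $A$ only if $(uz)^{-1}(q\beta)=z^{-1}R$ for all $z\in Z$.
\end{itemize}
By Fact~\ref{f-sen} these form a computable family of propositional formulas in the variables ``$u\in A$''.
By compactness their unsatisfiability is semidecidable.

For the last claim we show that $Y$ has a cut of level $j<\nm Y$ if and only if its frontier at level $j+1$ is cuttable.
Let $T$ be the prefix-free set of words on which $Y$ first reaches norm $j+1$.
If $(A,Z)$ is a cut of level $j$, then by (\ref{e-R}) no prefix of a word $w\in T$ lies in $A$.
So $(w^{-1}A,Z)$ is a cut of $w^{-1}Y$ with the same right factor.
Conversely, cuts $(A_w,Z)$ of the languages $w^{-1}Y$ with a common right factor give the cut $(\bigcup_{w\in T}wA_w,Z)$ of $Y$.
\qed\end{proof}

\begin{theorem}\label{t-llk}
Given a DPDA and $k\ge1$, it is decidable whether its language $L$ is LL($k$). If it is, an LL($k$) grammar can be computed.
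\end{theorem}
\begin{proof}
We may assume $L\neq\emptyset$.
By Facts~\ref{f-sen} and~\ref{f-rt} and Theorem~\ref{t-graded}, we can decide whether $L\$$ is the language of a deterministic graded process, and find one if so.
If there is none, $L$ is not LL($k$) by Lemma~\ref{l-nec}.
Otherwise, by Lemmas~\ref{l-nec}, \ref{l-suff} and~\ref{l-cuttable}, $L$ is LL($k$) if and only if cuttability recurs.
The negative case is semidecidable by Lemma~\ref{l-recur}.
The positive case is semidecidable by enumerating grammars and using Facts~\ref{f-sen} and~\ref{f-rs}.
\qed\end{proof}

\section{Undecidability of LL}\label{sec-undec}

When $k$ is not given, the number of possible cuts is no longer finite.
The identity
\[(1+b)(1+b^2+b^4)=(1+b^3)(1+b+b^2)\]
shows how much freedom there is.
The polynomial $1-b+b^2$, which is not a language, has moved from one factor to the other, and both factors are still languages.

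We build a language in which every cut has to move such a polynomial $X$.
Its negative terms will mark the configurations of a computation.
Multiplication on the left compares terms across the first counter, and multiplication on the right compares them across the second.
The lookahead is bounded exactly when $X$ is finite.

\subsection{Computation on a Grid}

Fix a two-counter machine $\mathcal M$ as in Fact~\ref{f-mor}.
In its undirected configuration graph, the component of the initial configuration is the computation itself.
No configuration repeats in this computation, so the component is finite if and only if $\mathcal M$ halts.

\begin{lemma}\label{l-grid}
One can compute a set $\mathcal N\subseteq\mathbb N\times\mathbb N$ of \emph{nodes}, a node $\nu_0$, and a finite set $D$ of positive integers with the following properties.
\begin{enumerate}
\item $\mathcal N$ is a finite union of products of ultimately periodic sets, and $y\ge1$ for every node $(x,y)$.
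\item Distinct nodes $(x,y)$ and $(x,y')$ satisfy $|y-y'|\ge6$.
\item If $\delta\in D$ and $(x,y)$, $(x+\delta,y')$ are nodes, then $|y-y'|=1$ or $|y-y'|\ge5$. In the first case we call them \emph{$\delta$-linked}.
\item In the undirected graph of all links, the component of $\nu_0$ is finite if and only if $\mathcal M$ halts.
\end{enumerate}
\end{lemma}
\begin{proof}
Represent the value $j$ of the second counter by $y=6j+6$.
Replace each instruction by a path of six steps through five fresh states.
Each step changes $y$ by one.
There are six steps up for an increment of $j$, six down for a decrement, and otherwise three up followed by three down.
The first counter $i$ is updated in the last step.

Number all states $1,\dots,n$, and represent state $s$ and value $i$ by $x=2^{n+2}i+2^s$.
Let $\mathcal N$ consist of the points of all configurations of $\mathcal M$, and the inner points of the paths of applicable instructions.
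Let $\nu_0$ be the point of the initial configuration, and let $D$ be the set of absolute changes of $x$ made by the steps.

Property 1 is clear.
Since $x$ determines the state, and the state determines $y$ modulo $6$, property 2 holds.
The differences $2^{s'}-2^s$ with $s\ne s'$ are nonzero and pairwise distinct modulo $2^{n+2}$, and two states are joined by at most one step.
So two nodes at horizontal distance $\delta\in D$ belong to the two states of the step that gave $\delta$, and their first counters differ as that step prescribes.
Their heights differ by $\pm1$ modulo $6$, which gives property 3.
They differ by exactly $1$ if and only if the nodes are consecutive on one of the paths.
Hence the graph of links is a subdivision of the configuration graph.
\qed\end{proof}

\subsection{A Matrix of Regular Languages}

Write $\at xh$ for the word $a^x\#b^h$, and call $x$ its \emph{column} and $h$ its \emph{height}.
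Let $\mathcal B=a^*\#b^*$.
Every word of $\mathcal B^+$ factors uniquely into words of $\mathcal B$.
For a node $\nu=(x,y)$ put $\sigma=(-1)^y$ and
\[m_\nu=\at x{20y},\qquad
\varphi^+_\nu=\sum_{h\in\{-20,\,20,\,\sigma,\,3\sigma,\,-4\sigma\}}\at x{20y+h},\qquad
\varphi_\nu=\varphi^+_\nu-m_\nu .\]
Let $G=\sum_{\nu\in\mathcal N}\varphi_\nu^+$.
Let $I=\{0,\star\}\cup D$, and for $j\in I$ define
\[C_0=1+b^{20},\qquad C_j=1+b+b^4\quad(j\ne0).\]
Call a subset of $\mathcal B$ \emph{sparse} if no two of its words in the same column differ in height by $1$, $3$, $4$ or $20$.
The product of a sparse set with any $C_j$ is a language.

\begin{lemma}\label{l-gadget}
\begin{enumerate}
\item $G$ is sparse, and $\varphi_\nu C_j$ is a language for all $\nu$ and $j$.
\item If $\nu=(x,y)$ and $\nu'=(x+\delta,y')$ are $\delta$-linked, then $a^\delta\varphi_\nu+\varphi_{\nu'}$ is a sparse set. It contains neither $a^\delta m_\nu$ nor $m_{\nu'}$.
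\end{enumerate}
\end{lemma}
\begin{proof}
We give heights relative to $20y$.

1. The differences within $\{\sigma,3\sigma,-4\sigma\}$ are $2$, $5$ and $7$.
The other differences within $\varphi_\nu^+$ are at least $16$ and are not $20$.
Different nodes of a column are far apart by Lemma~\ref{l-grid}(2).
So $G$ is sparse.

It remains to see that $m_\nu C_j\subseteq\varphi^+_\nu C_j$.
For $C_0$ we have $0=-20+20$ and $20=20+0$.
For $1+b+b^4$ and $\sigma=1$ we have $0=-4+4$, $1=1+0$ and $4=3+1$.
For $\sigma=-1$ we have $0=-1+1$, $1=-3+4$ and $4=4+0$.

2. Let $y'=y+1$; the other case is symmetric.
The two negative terms cancel against the terms at heights $0$ and $20$.
The remaining heights are
\[-20,\qquad \sigma,\ 3\sigma,\ -4\sigma,\qquad 20-\sigma,\ 20-3\sigma,\ 20+4\sigma,\qquad 40 .\]
Heights in different groups differ by at least $12$.
They never differ by $20$, since $\{1,3,-4\}$ and $\{-1,-3,4\}$ are disjoint and do not contain $0$.
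\qed\end{proof}

For $i\in I$ define series $K_i$ and $H_i$ as follows, where $\delta\in D$.
\begin{align*}
K_0&=1, & H_0&=G,\\
K_\star&=1, & H_\star&=G-m_{\nu_0},\\
K_\delta&=1+a^\delta, & H_\delta&=(1+a^\delta)G-\sum(a^\delta m_\nu+m_{\nu'}).
\end{align*}
The sum ranges over the $\delta$-linked pairs $(\nu,\nu')$ with $\nu$ on the left.
A node has at most one $\delta$-link on each side.
So $H_\delta$ is a sum of \emph{blocks}: $a^\delta\varphi_\nu+\varphi_{\nu'}$ for each linked pair, $a^\delta\varphi_\nu^+$ for each node without a $\delta$-link to the right, and $\varphi_{\nu'}^+$ for each node without one to the left.
By Lemma~\ref{l-grid}(2,3), different blocks in a column are at least $60$ apart.
Hence $H_\delta$ is sparse.

Let $\Theta=\{a,\#,b\}$ and let $e$ be a new letter.
Put $U_i=K_i+H_i+\mathcal B^+G$, and define
\[M_{ij}=U_iC_j\quad(i\ne\star),\qquad M_{\star j}=U_\star C_j+\Theta^*e\,M_{0j}.\]
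The three summands of $U_i$ involve words with zero, one, and at least two letters $\#$.
Lemma~\ref{l-gadget} therefore shows that every $M_{ij}$ is a language, although $H_\star$ has a negative term.
It is effectively regular by Lemma~\ref{l-grid}(1), and it contains $\epsilon$.

A \emph{factorization} of the matrix is a family of languages $A_i,R_j$ such that $M_{ij}=A_iR_j$ unambiguously for all $i,j\in I$.

\begin{lemma}\label{l-halt}
If $\mathcal M$ halts, then the matrix has a factorization with all $A_i$ regular and all $R_j$ finite.
\end{lemma}
\begin{proof}
Let $X$ be the sum of the $\varphi_\nu$ over the finite component of $\nu_0$.
Then $R_j=(1+X)C_j$ is a finite language by Lemma~\ref{l-gadget}(1).
Put $A'_i=U_i(1+X)^{-1}$, so that $A_i'=U_i-A_i'X$.
We check that $A_i'$ is a regular language.

Its part without $\#$ is $K_i$, and its part with one $\#$ is $H_i-K_iX$.
In the latter, a block belonging to a node outside the component is unchanged.
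Inside the component a block $\varphi_\nu^+$ becomes $m_\nu$, and a block $a^\delta\varphi_\nu^+$ becomes $a^\delta m_\nu$.
The block of a linked pair becomes $0$, since both nodes are in the component.
The block $\varphi_{\nu_0}$ of $H_\star$ also becomes $0$.
So this part is a regular subset of $\mathcal B$.

By induction the rest of $A_i'$ is supported on $\mathcal B^+\mathcal B$.
For $w\in\mathcal B^+$ and $v\in\mathcal B$ the coefficients satisfy
\[A_i'(wv)=G(v)-A_i'(w)X(v).\]
We have $G(v)=1$ where $X(v)=1$, and $G(v)=0$ where $X(v)=-1$.
So all coefficients are $0$ or $1$, and a finite automaton can compute them by this recursion.

Take $A_i=A_i'$ for $i\neq\star$, and $A_\star=A'_\star+\Theta^*e\,A_0$.
Then $A_iR_j=M_{ij}$ as series.
\qed\end{proof}

\begin{lemma}\label{l-loop}
If the matrix has a factorization with all $R_j$ finite, then $\mathcal M$ halts.
\end{lemma}
\begin{proof}
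All $A_i$ and $R_j$ contain $\epsilon$, so $A_i\subseteq M_{ij}$ and $R_j\subseteq M_{ij}$ for all $i,j$.
Discard the words containing $e$, and let a superscript $(n)$ denote the part with exactly $n$ letters $\#$.
We have $A_0^{(0)}\subseteq C_0\cap C_\star=\{\epsilon\}$.
Hence $R_j^{(0)}=C_j$, and then $A_i^{(0)}=K_i$.

The words with one $\#$ give the equations $A_i^{(1)}C_j+K_iR_j^{(1)}=H_iC_j$.
Put $X=G-A_0^{(1)}$.
The case $i=0$, followed by cancellation of $C_j$ in the other cases, yields
\begin{equation}\label{e-pos}
XC_j=R_j^{(1)}\ge0,\qquad H_i-K_iX=A_i^{(1)}\ge0 .
\end{equation}
Call a node $\nu$ \emph{active} if $X(m_\nu)<0$.
Since $H_\star(m_{\nu_0})=-1$, the node $\nu_0$ is active.

Let $\nu=(x,y)$ be active.
The coefficients of $XC_0$ at $\at x{20y}$ and $\at x{20y+20}$ are nonnegative.
Hence
\begin{equation}\label{e-up}
X(\at x{20y-20})>0\qquad\text{and}\qquad X(\at x{20y+20})>0 .
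\end{equation}
Now let $\nu=(x,y)$ and $\nu'=(x+\delta,y')$ be $\delta$-linked.
For $h\in\{20y,20y'\}$ the coefficient of $H_\delta$ at $\at{x+\delta}h$ is $0$.
So (\ref{e-pos}) gives
\[X(\at xh)+X(\at{x+\delta}h)\le0 .\]
If $\nu$ is active, then (\ref{e-up}) and the case $h=20y'$ show that $\nu'$ is active.
If $\nu'$ is active, the case $h=20y$ shows that $\nu$ is.
Thus the whole component of $\nu_0$ is active.

Finally, $C_0$ and $C_\star$ are coprime in $\mathbb Q[b]$.
A common root $\zeta$ would satisfy $|\zeta|=1$ and $1+\zeta+\zeta^4=0$.
Then $\zeta$ and $\zeta^4$ would be the two distinct primitive cube roots of unity, which is impossible.
As $XC_0$ and $XC_\star$ are polynomials, so is $X$.
The component of $\nu_0$ is therefore finite.
\qed\end{proof}

\subsection{The Language}

With new letters $c$ and $d_i$ for $i\in I$, define
\[L=\{\,c^n\,d_{j_0}\,w_1\,d_{j_1}\cdots w_n\,d_{j_n}\mid n\ge1,\ j_0,\dots,j_n\in I,\ w_t\in M_{j_{t-1}j_t}\text{ for }1\le t\le n\,\}.\]
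This language is accepted by a real-time DPDA with one stack symbol.
The stack counts the letters $c$, and the control checks the regular conditions.

\begin{lemma}\label{l-red}
$L$ is LL if and only if $\mathcal M$ halts.
\end{lemma}
\begin{proof}
Suppose $\mathcal M$ halts, and take the factorization of Lemma~\ref{l-halt}.
Let $N_j$ be the start symbol of the right-linear grammar of a DFA for $A_j$, with $\epsilon$-rules at the final states.
Add the following rules, for $j\in I$ and $r\in R_j$:
\[S\to cTJ',\qquad T\to cTJ\mid d_jN_j,\qquad J\to r\,d_jN_j,\qquad J'\to r\,d_j .\]
This grammar generates $L$.
Let $k$ exceed the length of every word of every $R_j$.
The rules for $T$, $J$ and $J'$ are clearly distinguished by $k$ letters.

Consider a DFA state for $A_i$ reached on a word $p$.
The lookahead of its $\epsilon$-rule begins with some $rd_j$, where $r\in R_j$.
If another rule had the same lookahead, the word $pr$ would have two factorizations in $A_iR_j$.
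So the grammar is LL($k$).

Conversely suppose $L$ is LL($k$).
The residual $Y=(c^nd_0)^{-1}L\$$ has norm $n+1$.
By Lemma~\ref{l-nec}, for large $n$ it has a cut $(A,Z)$ with right factor $R$ and $2\le\nm R\le n$.

Every word of $Y=AR$ contains exactly $n$ letters from $\{d_i\mid i\in I\}$.
So all words of $A$ contain the same number $m$ of them.
The shortest word $d_0^n\$$ shows that $m=\nm A$, so $1\le m\le n-1$.
Put $u_i=d_i^m$ and $v_j=d_j^{n-m}\$$, and define languages over $\Theta\cup\{e\}$ by
\[A_i=\{p\mid u_ip\in A\},\qquad R_j=\{r\mid rv_j\in R\}.\]
A word $w$ over $\Theta\cup\{e\}$ is in $M_{ij}$ if and only if $u_iwv_j\in Y$.
The unique factorization of this word in $AR$ splits $w$.
Hence the $A_i$ and $R_j$ form a factorization of the matrix.
In particular $\epsilon\in A_\star$, and $R_j\subseteq M_{0j}\subseteq\Theta^*$.

Suppose some $r\in R_j$ has $|r|\ge k$.
Then $\pre r\in Z$ and $u_\star\in A$.
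Moreover $re\in M_{\star j}$, so $u_\star\,re\,v_j\in Y$.
By (\ref{e-R}), $re\,v_j\in R$.
Thus $re\in R_j\subseteq\Theta^*$, a contradiction.
So all $R_j$ are finite, and $\mathcal M$ halts by Lemma~\ref{l-loop}.
\qed\end{proof}

The LL property is semidecidable by Theorem~\ref{t-llk}.
Together with Fact~\ref{f-mor} and Lemma~\ref{l-red} this gives the last main result.

\begin{theorem}\label{t-undec}
It is $\Sigma^0_1$-complete whether the language of a DPDA is LL($k$) for some $k$. This holds already for real-time DPDA with one stack symbol.
\end{theorem}

\begin{corollary}
No computable function of a DPDA bounds the least $k$ for which its language is LL($k$), among the DPDA whose language is LL.
\end{corollary}
\begin{proof}
Such a bound and Theorem~\ref{t-llk} would decide the LL property.
\qed\end{proof}

\section{Conclusion}\label{sec-concl}

\begin{figure}[t]
\begin{center}
\begin{tabular}{|l||c|c|}\hline
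 & LL($k$) for a given $k$ & LL($k$) for some $k$\\ \hline\hline
An LR grammar & Decidable~\cite{RS} & Decidable~\cite{RS}\\ \hline
The language of a DPDA & \textbf{Decidable} & \textbf{$\Sigma^0_1$-Complete}\\ \hline
The language of a PDA & \ Undecidable~\cite{RS}\ & \ Undecidable~\cite{RS}\ \\ \hline
\end{tabular}
\end{center}
\caption{Dividing Line for Top-Down Properties\label{fig-after}}
\end{figure}

Fig.~\ref{fig-after} shows the completed picture.
Equivalence of DPDA is decidable, and so is membership in each level of the LL hierarchy, yet membership in the hierarchy is not.
The obstruction needs only one counter and a matrix of regular languages.
By contrast, when there is no lookahead the control states can be analysed completely, even for nondeterministic normed processes.

Several questions remain.
We give no complexity bounds for Theorems~\ref{t-bpa} and~\ref{t-llk}.
A first step is the primitive recursive bound now known for min-plus determinization~\cite{AAS2}.
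Our proof of Theorem~\ref{t-bpa} depends on the norm, and does not cover unnormed processes.
It is also natural to ask whether the theorem survives for branching bisimilarity on the classes of PDA with silent transitions considered in~\cite{FY}.

\end{document}
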